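\documentclass[11pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ran}{Ran}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}

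\title{Skeletons and Expanders: unimodular trees have spectrally optimal finite approximations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every unimodular random tree is a local limit of finite graphs. We determine how well these graphs can expand. For every infinite ergodic unimodular random tree of bounded degree, the least possible limit of their nontrivial spectral radius is the spectral radius of the Bernoulli graphing, and this value is attained. Thus the tree is a limit of almost Ramanujan graphs exactly when its skeleton Markov chain obeys the Ramanujan bound. As an application, the correlation inequality of Backhausz, Szegedy and Vir\'ag characterizes the invariant processes that can be modelled on almost Ramanujan graphs.

We also go beyond trees. Every aperiodic treeable graphing with spectral gap is a local limit of expanders, but the sharp statement fails for a finite-range random walk on a free group.
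\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A local limit of bounded degree finite graphs is described by a unimodular random graph $(G,o)$. The limit does not determine the spectral gap of the finite graphs, but it does restrict it. Any function computed locally from iid vertex labels can be evaluated on the finite graphs, so they expand no better than the \emph{Bernoulli graphing} $\cB$ of $(G,o)$. For the regular tree this is the Alon--Boppana bound.

Jard\'on-S\'anchez and T\'oth \cite{JT} identified the size of this obstruction. Write $\rho(\cdot)$ for the norm of the Markov operator of a finite graph or graphing on the orthogonal complement of the constants. They proved that $\rho(\cB)$ is the larger of the spectral radius $\rho(G,o)$ and the nontrivial spectral radius $\rho_S$ of the \emph{skeleton}, the Markov chain on isomorphism classes of rooted graphs that moves the root to a random neighbor. They asked which unimodular random graphs, in particular which non-atomic ones, are limits of finite models satisfying a matching upper bound. Our main result is that all trees are.

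\begin{theorem}\label{thm:main}
Let $(T,o)$ be an infinite ergodic unimodular random tree of bounded degree, with Bernoulli graphing $\cB$. There are finite graphs $G_n$ converging locally to $(T,o)$ such that
\[
\rho(G_n)\longrightarrow\rho(\cB)=\max\{\rho(T,o),\rho_S\}.
\]
Every sequence converging locally to $(T,o)$ has $\liminf\rho(G_n)\ge\rho(\cB)$.
\end{theorem}

In particular, $(T,o)$ is a limit of \emph{almost Ramanujan} graphs, meaning that $\rho(G_n)\to\rho(T,o)$, if and only if $\rho_S\le\rho(T,o)$. An example of Fr\k{a}czyk, presented in \cite{JT}, shows that this condition is not automatic.

\subsection{Sofic trees and Ramanujan graphs}

Theorem~\ref{thm:main} joins two lines of work. The first shows that unimodular random trees are limits of finite graphs. This is due to Bowen \cite{Bo03} and Elek \cite{El}; see also \cite{BLS,EL}. These results apply to all trees and make no assertion about spectral gaps. In the opposite direction, Sarkar \cite{Sa} showed that limits of expanders are ergodic.

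The second line produces optimal spectral gaps for particular trees. It includes the constructions of \cite{LPS,MSS}, Friedman's theorem \cite{Fr}, and the theorem of Bordenave and Collins on random lifts \cite{BC}. Closest to the present paper is the recent work of Bowen \cite{Bo26}, who proved strong convergence of the degree regular block model and so treated colorings of the regular tree by finite-state Markov chains. In all these results the limit is specified by a finite amount of data. We make no such assumption, and we can prescribe any coloring of the tree. Write $\lambda(\cdot)$ for the top of the spectrum of the Markov operator on the complement of the constants.

\begin{theorem}\label{thm:graphing}
Let $\cT$ be an aperiodic acyclic graphing with a Borel coloring by finitely many colors. There are finite colored graphs $G_n$ converging locally to $\cT$ with $\limsup\rho(G_n)\le\rho(\cT)$. For each $r$ and all large $n$, every colored $r$-ball of $G_n$ occurs in $\cT$ with positive probability. The same statement holds with $\lambda$ in place of $\rho$.
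\end{theorem}

This identifies all the local consequences of being almost Ramanujan. A \emph{block factor} $f$ of a coloring of the $d$-regular tree $T_d$ assigns to each vertex $v$ a real number $f_v$, determined by the isomorphism class of the colored ball of a fixed radius around $v$. Backhausz, Szegedy and Vir\'ag \cite{BSV} proved the inequality below for factors of iid.

\begin{corollary}\label{cor:process}
Let $d\ge3$. An $\mathrm{Aut}(T_d)$-invariant random coloring of $T_d$ with finitely many colors is the local limit of colorings of $d$-regular graphs with $\rho(G_n)\to2\sqrt{d-1}/d$ if and only if every block factor $f$ of the coloring satisfies
\begin{equation}\label{eq:BSV}
|\Cov(f_u,f_v)|\le\Big(1+\frac{d-2}{d}\,k\Big)(d-1)^{-k/2}\,\Var(f_u),\qquad k=\mathrm{dist}(u,v),
\end{equation}
for all vertices $u,v$.
\end{corollary}

The usual finite models of a tree cut every edge and reconnect the halves according to their depth-$r$ neighborhoods \cite{Bo03,El,BCa}. This compresses the non-backtracking operator to a finite-dimensional space, and a compression of a non-normal operator can acquire new eigenvalues. We instead let each edge remember its neighborhood to a \emph{random} depth, with a spread-out law read off from the Green function. Information at each depth then behaves as it does in the original graphing, but at a spectral parameter farther from the spectrum. The averaging is inspired by Arveson's quasicentral approximate units \cite{Ar}. A separate operator inequality transfers the resulting bound to finite graphs.

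\subsection{Beyond trees}

A graphing is \emph{treeable} if, off a null set, some acyclic Borel graph has the same components. An \emph{expander sequence} is a sequence of graphs of uniformly bounded degree and growing size with $\sup_n\lambda(G_n)<1$.

\begin{theorem}\label{thm:treeable}
Every aperiodic treeable graphing $\cG$ with $\lambda(\cG)<1$ is the local limit of an expander sequence. Consequently, an infinite ergodic unimodular random graph $(G,o)$ with treeable Bernoulli graphing is a local limit of expanders if and only if $\rho(G,o)<1$ and its skeleton has a spectral gap.
\end{theorem}

Soficity would not suffice here, at least for labelled graphs: Kun and Thom \cite{KT} give non-amenable sofic groups with no sofic approximation by expanders. Our last result shows that the sharp constant in Theorem~\ref{thm:graphing} is special to trees. That theorem also holds for weighted and labelled trees (see Theorem~\ref{thm:core}), but it fails for quasi-trees.

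\begin{theorem}\label{thm:counter}
There are a finitely generated free group $F$, a free probability measure preserving action of $F$ with a Borel $2$-coloring, and a finitely supported symmetric generating probability measure $\nu$ on $F$ with the following property. Let $\cG$ be the Schreier graphing with edges labelled by the support of $\nu$ and weighted by $\nu$. Then every sequence of finite labelled colored graphs converging locally to $\cG$ has $\liminf\rho(G_n)>2\rho(\cG)$.
\end{theorem}

In particular, no finite models of this action converge strongly to its Koopman representation. So the strong convergence of \cite{BC,Bo26} does not extend to all actions of free groups, although by Theorem~\ref{thm:graphing} its consequence for the spectral gap of the simple random walk does.

\medskip
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:initial} contains the lower bounds and a normal form for operators on trees, and Section~\ref{sec:rewire} the probabilistic estimate. Theorems~\ref{thm:main} and~\ref{thm:graphing} and Corollary~\ref{cor:process} are proved in Section~\ref{sec:trees}, and Theorems~\ref{thm:treeable} and~\ref{thm:counter} in Section~\ref{sec:beyond}.

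\section{Preliminaries}\label{sec:prelim}

\subsection{Fundamental notions and results}

All graphs have bounded degree, with the bound denoted by $D$, and all Hilbert spaces are real. A \emph{graphing} is a Borel graph on a standard probability space $(X,\mu)$ such that the measure $\vec\mu(S)=\int|\{y:(x,y)\in S\}|\,d\mu(x)$ on the set $\vec E$ of oriented edges is invariant under reversal. It is \emph{aperiodic} if almost every component is infinite, and then $\mu$ is non-atomic. Its Markov operator $\cM$ is self-adjoint on $L^2(X,\deg d\mu)$. All other operators act on $L^2(X,\mu)$ or $L^2(\vec E,\vec\mu)$, with counting measure for finite graphs.

A \emph{coloring} is a Borel map to a finite set. By \cite{KST}, for every $R$ a coloring can be refined so that distinct points within distance $R$ have different colors. After this, any Borel function on edges with finitely many values can be recorded in the colors of the endpoints. Finite colored graphs \emph{converge locally} to a colored graphing if, for every $r$, the law of the colored $r$-ball around a uniform vertex converges to its law under $\mu$.

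The Bernoulli graphing of $(G,o)$ lives on rooted graphs with iid uniform $[0,1]$-labels, and its edges move the root to a neighbor. Almost surely its component is isomorphic to $G$. Define $\rho_S$ and $\lambda_S$ for the skeleton in the same way as $\rho$ and $\lambda$, taking both to be $0$ if the skeleton has only one state.

\begin{theorem}[\cite{JT}, Theorems 1.1 and 3.1]\label{thm:JT}
Let $(G,o)$ be infinite and ergodic. On functions that ignore the labels, the Markov operator of $\cB$ is that of the skeleton. On their orthogonal complement, its spectrum contains that of $G$ and lies in $[-\rho(G,o),\rho(G,o)]$. Hence $\rho(\cB)=\max\{\rho(G,o),\rho_S\}$ and $\lambda(\cB)=\max\{\rho(G,o),\lambda_S\}$.
\end{theorem}

We need only one fact about random permutations, and any bound of the form $o(t)$ would do.

\begin{theorem}[a special case of \cite{BC}]\label{thm:BC}
Fix $t\ge1$. With probability tending to $1$ as $N\to\infty$, the sum of $t$ independent uniform $N\times N$ permutation matrices has norm at most $2\sqrt t$ on zero-sum vectors.
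\end{theorem}

\subsection{The index and the Bethe Hessian}

The \emph{index} $\ind(L)$ of a bounded self-adjoint operator is the rank of its negative part. It is unchanged by the substitution $L\mapsto\gamma L\gamma$ for invertible self-adjoint $\gamma$. It is at most $m$ if and only if $L+R\ge0$ for some $R\ge0$ of rank at most $m$.

Given a bounded function $W$ on vertices and a bounded symmetric function $c\ge0$ on edges, put
\[
A_cf(x)=\sum_{y\sim x}c(x,y)f(y),\qquad L^\pm=W\mp A_c .
\]
On a tree, $L^+$ and $L^-$ are conjugate by the $\pm1$-valued function of the bipartition.

Throughout, $\varphi(t)=t/(1+t)$. Note that $\varphi(0)=0$ and $\varphi\le\frac12$ on $(-1,1)$. Let $U$ be reversal of oriented edges, and let $\iota f(x,y)=f(x)$. For a symmetric function $\theta$ on edges with $\sup|\theta|<1$, define
\[
\Phi(\theta)=\iota^*\varphi(\theta U)\iota,\qquad\text{that is,}\qquad
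\Phi(\theta)f(x)=\sum_{y\sim x}\frac{\theta(x,y)f(y)-\theta(x,y)^2f(x)}{1-\theta(x,y)^2}.
\]
The operator $1-\Phi(\theta)$ is the \emph{Bethe Hessian}, familiar from the weighted Ihara--Bass formula \cite{WF,SKZ}.

\begin{lemma}\label{lem:compress}
If $u$ is self-adjoint, $\|u\|<1$, and $P$ is an orthogonal projection, then $\varphi(u)\le(1-P)+\varphi(PuP)$.
\end{lemma}

\begin{proof}
We have $\langle(1+u)^{-1}f,f\rangle=\sup_g\big(2\langle f,g\rangle-\langle(1+u)g,g\rangle\big)$. Restricting to $g\in\ran P$ gives $(1+u)^{-1}\ge P(1+PuP)^{-1}P=P-\varphi(PuP)$. Now use $\varphi(u)=1-(1+u)^{-1}$.
\end{proof}

\section{Initial results}\label{sec:initial}

\subsection{Two bounds of Alon--Boppana type}

The arguments in this subsection are standard; compare \cite{HLS,JT}.

\begin{lemma}\label{lem:lower}
If $G_n$ converges locally to an infinite $(G,o)$ with Bernoulli graphing $\cB$, then $\liminf\rho(G_n)\ge\rho(\cB)$ and $\liminf\lambda(G_n)\ge\lambda(\cB)$.
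\end{lemma}

\begin{proof}
Functions that depend on finitely many binary digits of the labels in a ball of fixed radius are dense in $L^2$. Take such a function $f\ne0$ of degree-weighted mean zero, and evaluate it on $G_n$ with iid labels. Values at distant vertices are independent. By Chebyshev's inequality and local convergence, the mean, the norm and the Rayleigh quotient of the resulting function converge in probability to those of $f$. Both bounds follow from the variational principle.
\end{proof}

\begin{lemma}\label{lem:local}
Let $\cT$ be an acyclic graphing on a non-atomic space, and suppose that $W$ and $c$ are determined by a coloring. If $L^+$ or $L^-$ has finite index on $L^2(X)$, then both are nonnegative on $\ell^2$ of almost every component.
\end{lemma}

\begin{proof}
Otherwise, for either sign, there are $R$ and a set $Y$ of positive measure such that for $x\in Y$ the ball $B(x,R)$ supports a function $f_x$ with $\langle L^\pm f_x,f_x\rangle<0$. Refine the coloring to be injective on balls of radius $2R+1$. Shrink $Y$ so that all the colored balls $B(x,R)$, $x\in Y$, are isomorphic, and choose the $f_x$ to correspond. Distinct points of $Y$ now have the same color, so their distance exceeds $2R+1$. For $Y'\subset Y$ of positive measure, the quadratic form is negative at $\sum_{x\in Y'}f_x$, by invariance of $\vec\mu$. Disjoint sets $Y'$ give functions that are orthogonal for this form. As $\mu$ is non-atomic, the index is infinite.
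\end{proof}

\subsection{A normal form from the Green function}

The next lemma expresses the classical factorization of the Green function along paths in a tree.

\begin{lemma}\label{lem:normal}
Let $T$ be a tree and suppose that $W\mp A_c\ge\eta>0$ on $\ell^2(T)$. For $s\in[0,1]$ put
\[
g_s=(W-sA_c)^{-1},\qquad\gamma_s(x)=g_s(x,x)^{1/2},\qquad\theta_s(x,y)=\frac{g_s(x,y)}{\gamma_s(x)\gamma_s(y)}\quad(x\sim y).
\]
There are $C$ and $\bar\theta<1$, depending only on $D$, $\eta$ and the bounds on $W$ and $c$, such that:
\begin{enumerate}[(i)]
\item $1/C\le\gamma_s\le C$, and $s\mapsto\theta_s(x,y)$ is nondecreasing and $C$-Lipschitz, with $\theta_0=0$ and $\theta_1\le\bar\theta$;
\item $\gamma_s(W\mp sA_c)\gamma_s=1-\Phi(\pm\theta_s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By convexity $W-sA_c\ge\eta$ and $W\ge\eta$. The bounds on $\gamma_s$ follow, and the resolvent identity gives the Lipschitz bound. Also $\|W^{-1/2}A_cW^{-1/2}\|<1$, so $g_s=\sum_ks^k(W^{-1}A_c)^kW^{-1}$ is a convergent sum over walks with nonnegative weights. Splitting a walk at its first visit to $y$ gives $g_s(x,y)=F_s(x,y)g_s(y,y)$, where $F_s(x,y)$ is a power series in $s$ with nonnegative coefficients. Thus $\theta_s(x,y)^2=F_s(x,y)F_s(y,x)$ is nondecreasing. Since $g_s$ is positive definite, $\theta_s<1$.

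Fix $s$ and $x$, and write $\theta_y=\theta_s(x,y)$. A walk between distinct neighbors $y,y'$ of $x$ passes through $x$. So the $(y,y')$ entry of $\gamma_s^{-1}g_s\gamma_s^{-1}$ is $\theta_y\theta_{y'}$. Let $h_x$ and $h_y$, $y\sim x$, be the entries in row $x$ of its inverse $\gamma_s(W-sA_c)\gamma_s$. Then
\[
h_x+\sum_{y\sim x}h_y\theta_y=1,\qquad h_x\theta_y+h_y+\sum_{y'\ne y}h_{y'}\theta_{y'}\theta_y=0 .
\]
These give $h_y=-\theta_y/(1-\theta_y^2)$ and $h_x=1+\sum_y\theta_y^2/(1-\theta_y^2)$, which is (ii) for the upper sign. The lower sign changes only the sign of the off-diagonal entries. Finally $\theta_y/(1-\theta_y^2)=sc(x,y)\gamma_s(x)\gamma_s(y)$ is bounded, which gives $\bar\theta$.
\end{proof}

\section{Random rewiring inside blocks}\label{sec:rewire}

Let $V$ be a set of $n$ vertices with a family of subsets called \emph{blocks}. The \emph{incidence graph} joins each block to its elements. Matrices on $\ell^2(h)$, for a block $h$, are extended by zero to $\ell^2(V)$.

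\begin{proposition}\label{prop:rewire}
Fix $D$, $M$, $C_0$, $\bar\theta<1$, $\Lambda\ge1$ and $\delta>0$, and let $n$ be large. Suppose that each block has at most $M$ elements, each vertex lies in at most $D$ blocks, and the incidence graph has girth at least $\frac12\sqrt{\log n}$. Let $u_h$ be independent random symmetric matrices on $\ell^2(h)$, each taking finitely many values, with zero diagonal and $\|u_h\|\le\bar\theta$. Put
\[
\Phi=\sum_h\varphi(u_h),\qquad\bar\Phi=\sum_h\varphi(\EE u_h).
\]
If $\bar\Phi\le\Lambda+R$ for a symmetric matrix $R$ with entries of size at most $C_0/n$, then $\Phi\le\Lambda+R+\delta$ with probability at least $1-1/n$.
\end{proposition}

When the blocks are the edges of a regular graph and the $u_h$ are random signs, this is a form of the theorem of Mohanty, O'Donnell and Paredes on random signings \cite{MOP}. Our proof does not count walks. Its exponential clocks are borrowed from the graph decompositions of \cite{MPX}.

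\begin{proof}
Let $\Omega=\prod_h\Omega_h$ be the probability space of the $u_h$. We have the orthogonal decomposition $L^2(\Omega)=\bigoplus_S\cF_S$ over sets $S$ of blocks, where $\cF_S=\bigotimes_{h\in S}L^2_0(\Omega_h)$ and $L^2_0$ denotes mean zero functions. Random matrices act on $\ell^2(V)\otimes L^2(\Omega)$ by multiplication. Let $\cK_j$ be the sum of the spaces $\ell^2(V)\otimes\cF_S$ with $|S|\le j$, and set
\[
k=\lceil(\log n)^2\rceil,\qquad\ell=(\log n)^{1/3},\qquad\eta=\frac{3\log\log n}{\ell}.
\]
The main task is to prove that, uniformly,
\begin{equation}\label{eq:low}
\langle\Phi F,F\rangle\le\langle(\Lambda+R)F,F\rangle+o(1)\|F\|^2\qquad(F\in\cK_k).
\end{equation}

\emph{Anchors.} Give the blocks auxiliary independent exponential variables $t_h$ of rate $\eta$. Let $v$ be a node of the incidence graph and $S$ a set of blocks. Give each $s\in S$ the score $t_s-\mathrm{dist}(v,s)$, and give an extra candidate $*$ the score $0$. The \emph{anchor} $a(v,S)$ is the candidate with the highest score, which is almost surely unique.

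The anchor leads by more than $2$ with probability at least $1-4\eta$. Indeed, fix $s\in S$, and condition on the other clocks and on the event that $s$ has the highest score among the blocks and that this score is at least $-2$. This event says that $t_s$ exceeds a threshold. By lack of memory, it does so by more than $4$ with probability $e^{-4\eta}$, and then $s$ leads by more than $2$. These events are disjoint for different $s$, and if none occurs then $*$ leads by more than $2$.

Let $h\notin S$ and $|S|\le k$. Call $(h,S)$ \emph{good} if $t_s\le\ell$ for all $s\in S\cup\{h\}$, and both $a(h,S)$ and $a(h,S\cup\{h\})$ lead by more than $2$. The pair is bad with probability at most $p=(k+1)e^{-\eta\ell}+8\eta=o(1)$. For a good pair and $x\in h$,
\[
a(x,S)=a(h,S),\qquad a(x,S\cup\{h\})=a(h,S\cup\{h\}).
\]
The second anchor is $h$ or $a(h,S)$, and it is not $*$, because $h$ has score $t_h>0$ at $h$.

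\emph{An inequality for each block.} Fix a shortest path from each vertex to each block in its component. Let $Q_*$ project onto the sum of the spaces $\delta_x\otimes\cF_S$ with $a(x,S)=*$. Let $Q_h$ project onto the sum of those for which $a(x,S)$ is a block and the path from $x$ to it begins with $h$. Then $Q_*+\sum_hQ_h=1$.

For $h\notin S$, the space
\[
\cK_{h,S}=\ell^2(h)\otimes(\cF_S\oplus\cF_{S\cup\{h\}})=\ell^2(h)\otimes L^2(\Omega_h)\otimes\cF_S
\]
is invariant under $u_h$, $\EE u_h$, $Q_h$ and $Q_*$. We claim that for a good pair
\begin{equation}\label{eq:block}
\varphi(u_h)\le Q_h+Q_*\varphi(\EE u_h)Q_*\qquad\text{on }\cK_{h,S}.
\end{equation}
We apply Lemma~\ref{lem:compress} on $\cK_{h,S}$ with $P=1-Q_h$.

If $a(h,S)=*$, then $a(h,S\cup\{h\})=h$. Hence $P=Q_*$ is the projection onto $\ell^2(h)\otimes\cF_S$, and $Pu_hP=(\EE u_h)P$. This gives \eqref{eq:block}.

If $a(h,S)=s$ is a block, then $\mathrm{dist}(h,s)<\ell$. The ball of radius $\ell+2$ around $s$ is a tree. So exactly one $x_0\in h$ is closer to $s$ than $h$ is, and the path to $s$ from any other $x\in h$ begins with $h$. Whether $a(h,S\cup\{h\})$ is $s$ or $h$, it follows that $\ran P\subset\delta_{x_0}\otimes L^2(\Omega)$. The diagonal of $u_h$ vanishes, so $Pu_hP=0$. Since $Q_*=0$ on $\cK_{h,S}$, we again get \eqref{eq:block}.

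\emph{Summation.} For bad pairs, \eqref{eq:block} holds after adding $C_1=2/(1-\bar\theta)$ to the right side. For each $h$, the operators $\varphi(u_h)$, $Q_h$ and $Q_*\varphi(\EE u_h)Q_*$ vanish on the complement of $\bigoplus_S\cK_{h,S}$. Let $F\in\cK_k$, and let $F_{h,S}$ be its projection onto $\cK_{h,S}$. Summing over $h$ and $S$, and using $\bar\Phi\le\Lambda+R$ and $\Lambda\ge1$, we get
\begin{align*}
\langle\Phi F,F\rangle&\le\|(1-Q_*)F\|^2+\langle\bar\Phi Q_*F,Q_*F\rangle+C_1\sum_{(h,S)\text{ bad}}\|F_{h,S}\|^2\\
&\le\Lambda\|F\|^2+\langle RQ_*F,Q_*F\rangle+C_1\sum_{(h,S)\text{ bad}}\|F_{h,S}\|^2 .
\end{align*}
Now average over the clocks. The last sum has mean at most $pD\|F\|^2$. On $\ell^2(V)\otimes\cF_S$, the projection $Q_*$ deletes the set $Z_S=\{x:a(x,S)\ne*\}$. By the Hilbert--Schmidt bound, $Q_*RQ_*-R$ has norm at most $2C_0\sqrt{|Z_S|/n}$ there. With probability at least $1-p$ we have $|Z_S|\le k(D+M)^{\ell+1}=n^{o(1)}$. So this norm has mean $o(1)$, uniformly in $S$. This proves \eqref{eq:low}.

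\emph{Moments.} Choose a constant $C_2$ such that $H=\Phi-R+C_2$ is always nonnegative. By \eqref{eq:low}, the compression of $H$ to $\cK_k$ has norm at most $\Lambda'=\Lambda+C_2+\delta/2$. Since $H\cK_j\subset\cK_{j+1}$,
\[
\EE\tr H^{2k}=\sum_{x\in V}\|H^k(\delta_x\otimes1)\|^2\le n\Lambda'^{\,2k}.
\]
By Markov's inequality, $\|H\|\le n^{1/k}\Lambda'$ with probability at least $1-1/n$. As $n^{1/k}\to1$, the proposition follows.
\end{proof}

\section{Trees have optimal finite approximations}\label{sec:trees}

We prove the following more general statement. Since $W$ and $c$ are functions of the colors, $L^\pm$ is defined on any graph with the same set of colors.

\begin{theorem}\label{thm:core}
Let $\cT$ be a colored acyclic graphing on a non-atomic space. Let $W$ and $c\ge0$ be determined by the colors, and suppose that at least one of $m_\pm=\ind(L^\pm_\cT)$ is finite. For every $r\ge1$ and $\eps>0$ there are arbitrarily large finite colored graphs $G$ such that:
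\begin{enumerate}[(a)]
\item every colored $r$-ball of $G$ occurs in $\cT$ with positive probability, and the laws of the colored $r$-balls of $G$ and $\cT$ are within $\eps$ in total variation;
\item $\ind(L^\pm_G+\eps)\le m_\pm$ for both signs.
\end{enumerate}
\end{theorem}

Below, $\pm$ ranges over the signs with $m_\pm<\infty$. Constants $C$ depend only on $D$, $W$, $c$ and $\eps$.

\subsection{Discretization}

Put $\widetilde W=W+\eps/2$. By Lemma~\ref{lem:local}, Lemma~\ref{lem:normal} applies to $\widetilde W$ and $c$ on almost every component, with $\eta=\eps/2$. It gives Borel functions $\gamma_s$ and $\theta_s$. On $L^2(X)$ we have $\widetilde W\mp sA_c\ge sL^\pm$, because $\widetilde W\ge0$. Hence
\[
\ind\big(1-\Phi(\pm\theta_s)\big)\le m_\pm\qquad(0\le s\le1).
\]

Let $J$ be a large perfect square. For $0\le j\le J$ put
\[
s_j=1-j/J,\qquad\vartheta_j=\lfloor J\theta_{s_j}\rfloor/J,\qquad\hat\gamma=\lceil J\gamma_1\rceil/J .
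\]
Then $\bar\theta\ge\vartheta_0\ge\dots\ge\vartheta_J=0$ and $|\vartheta_i-\vartheta_j|\le C|i-j|/J$. Let $R_j^\pm\ge0$ be the negative part of $1-\Phi(\pm\theta_{s_j})$. It has rank at most $m_\pm$, and $\Phi(\pm\theta_{s_j})\le1+R_j^\pm$.

Refine the coloring so that:
\begin{itemize}
\item distinct points within distance $2$ have different colors;
\item $\hat\gamma$ and all the $\vartheta_j$ are determined by the colors;
\item the projection $P$ onto functions of the color satisfies $\|(1-P)R_j^\pm\|\le1/J$ for all $j$.
\end{itemize}
The last condition can be met because the $R_j^\pm$ are finitely many operators of finite rank.

\subsection{Remembering a random depth}

Deleting an edge $(x,y)$ leaves a \emph{backward branch} rooted at $x$ and a \emph{forward branch} rooted at $y$. The \emph{$k$-type} of $(x,y)$ is the pair of these colored rooted trees, truncated at depth $k$. It determines the colored ball $B(x,k)$. Conversely, $B(x,k+1)$ determines the $k$-types of the edges leaving $x$.

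For $0\le j<J$, let $P_j$ project $L^2(X)$ onto functions of the colored $(r+j)$-ball. Let $E_j$ project $L^2(\vec E)$ onto functions of the $(r+j)$-type. Put $P_J=1$ and $E_J=1$, and put $P_j=0$ and $E_j=0$ for $j<0$. The $E_j$, the $\vartheta_i$ and $U$ all commute, and
\begin{equation}\label{eq:nested}
\iota\ran P_j\subset\ran E_j,\qquad\iota^*\ran E_{j-1}\subset\ran P_j .
\end{equation}
Define
\begin{equation}\label{eq:K}
K=\sum_{j=0}^{J-1}(\vartheta_j-\vartheta_{j+1})UE_j=\sum_{j=0}^{J}\vartheta_jU(E_j-E_{j-1}),\qquad\Psi^\pm=\iota^*\varphi(\pm K)\iota .
\end{equation}
The first expression for $K$ describes an edge that remembers depth $r+j$ with probability $(\vartheta_j-\vartheta_{j+1})/\vartheta_0$. The second shows that $\|K\|\le\bar\theta$, and that $\varphi(\pm K)=\varphi(\pm\vartheta_jU)$ on $\ran(E_j-E_{j-1})$.

\begin{proposition}\label{prop:depth}
We have $\Psi^\pm\le1+CJ^{-1/2}+P_0R_0^\pm P_0$.
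\end{proposition}

\begin{proof}
Call $\ran(P_i-P_{i-1})$ \emph{level} $i$, for $0\le i\le J$. By \eqref{eq:nested}, $\iota$ maps level $i$ into $\ran(E_i-E_{i-2})$. So $\Psi^\pm$ is block tridiagonal with respect to the levels.

Put $\ell=\sqrt J$, and let $f$ lie in the sum of the levels $a,\dots,a+\ell-1$. Then $\iota f$ has components only in the spaces $\ran(E_j-E_{j-1})$ with $|j-a|\le\ell$. On these spaces $\varphi(\pm K)$ is within $C\ell/J$ of $\varphi(\pm\vartheta_aU)$, which in turn is within $C/J$ of $\varphi(\pm\theta_{s_a}U)$. Therefore
\[
\langle\Psi^\pm f,f\rangle\le(1+C/\ell)\|f\|^2+\langle R_a^\pm f,f\rangle .
\]
By the choice of the coloring, $\|R_a^\pm-P_0R_a^\pm P_0\|\le2/J$. If $a\ge1$, then $P_0f=0$. So for every $a$,
\begin{equation}\label{eq:window}
\langle\Psi^\pm f,f\rangle\le(1+C/\ell)\|f\|^2+\langle P_0R_0^\pm P_0f,f\rangle .
\end{equation}

Now let $f$ be arbitrary. Choose a residue modulo $\ell$ uniformly at random, and cut $\{0,\dots,J\}$ into intervals $I$ just before each index with that residue. Write $f=\sum_If_I$ accordingly. Each pair of consecutive levels is separated with probability $1/\ell$. As $\Psi^\pm$ is block tridiagonal, the mean of $\sum_I\langle\Psi^\pm f_I,f_I\rangle$ is within $2\|\Psi^\pm\|\|f\|^2/\ell$ of $\langle\Psi^\pm f,f\rangle$. Apply \eqref{eq:window} to each $f_I$. Its last term is nonzero only for the interval containing $0$, where $P_0f_I=P_0f$. Since $\|\Psi^\pm\|\le C$, the proposition follows.
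\end{proof}

\subsection{A finite base}

We now pass to integers, as in \cite{Bo03,El}. A \emph{vertex type} $p$ is a colored $(r+J)$-ball of positive measure. A \emph{port type} $q$ is an $(r+J-1)$-type of positive measure, and $\mathcal Q$ denotes the set of port types. Each $p$ determines the set $\partial p\subset\mathcal Q$ of types of the edges leaving its root. These types are distinct, because the neighbors of the root have distinct colors.

Write $K=\vartheta_0\mathcal N$, where $\mathcal N=\sum_j\vartheta_0^{-1}(\vartheta_j-\vartheta_{j+1})UE_j$ on $\{\vartheta_0>0\}$ and $\mathcal N=UE_0$ on $\{\vartheta_0=0\}$. This operator is self-adjoint, preserves positivity and fixes the constants. The numbers $a(p)=\mu(p)>0$ and $b(q,q')=\langle\mathcal N\one_q,\one_{q'}\rangle\ge0$ therefore satisfy
\begin{equation}\label{eq:system}
\begin{gathered}
b(q,q')=b(q',q),\qquad b(q):=\sum_{q'}b(q,q')=\sum_{p:\,q\in\partial p}a(p),\\
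b(q,q')=0\quad\text{unless the $r$-types of $q$ and $q'$ are reverses of each other.}
\end{gathered}
\end{equation}
For any solution with $a>0$ and $b\ge0$, define matrices
\[
I_{qp}=\one_{\{q\in\partial p\}}\sqrt{\frac{a(p)}{b(q)}},\qquad
\widehat K_{qq'}=\frac{\vartheta_0(q)\,b(q,q')}{\sqrt{b(q)b(q')}},\qquad
\widehat\Psi^\pm=I^*\varphi(\pm\widehat K)I .
\]
They depend continuously on $(a,b)$ and are invariant under scaling, and $\|\widehat K\|\le\bar\theta$. For the original solution, $\widehat\Psi^\pm$ is the compression of $\Psi^\pm$ to functions of the vertex type. This is because $\varphi(\pm K)=E_{J-1}\varphi(\pm K)E_{J-1}$.

The system \eqref{eq:system} is linear and homogeneous, with integer coefficients. So we can approximate the original solution by a rational one with the same zeros, and then scale. We obtain an \emph{integer} solution such that the normalized $a$ is within $\eps$ of the law of the vertex type, $b_{\min}=\min_qb(q)\ge100|\mathcal Q|^2$, and, by Proposition~\ref{prop:depth},
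\begin{equation}\label{eq:base}
\widehat\Psi^\pm\le1+CJ^{-1/2}+\widehat R^\pm,\qquad\widehat R^\pm\ge0,\quad\operatorname{rank}\widehat R^\pm\le m_\pm .
\end{equation}

Take a set $B$ with $a(p)$ vertices of each type $p$. Give a vertex of type $p$ one \emph{port} of each type in $\partial p$. Let $\Pi$ be the set of ports, and $v(e)$ the vertex of the port $e$. Adjacent colors differ, so $b(q,q)=0$. Hence $\Pi$ has a perfect matching with $b(q,q')$ pairs between the types $q$ and $q'$. Let $\pi$ be its conjugate by a uniformly random type-preserving permutation of $\Pi$. Viewed as a matrix, $\pi$ has zero diagonal, and
\begin{equation}\label{eq:mean}
\EE[\vartheta_0\pi]=\mathsf E\,\widehat K\,\mathsf E^*,
\end{equation}
where $\mathsf E\colon\RR^{\mathcal Q}\to\ell^2(\Pi)$ is the isometry $\delta_q\mapsto\one_q/\sqrt{b(q)}$.

\subsection{Placing the blocks}

Given permutations $\sigma_e$ of $[N]$, $e\in\Pi$, define blocks in $V=B\times[N]$ by
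\[
\{(v(e),\sigma_e(h)):e\in\Pi\},\qquad h\in[N].
\]
The incidence graph, with one edge for each pair $(e,h)$, is an $N$-lift of a fixed multigraph. This multigraph joins a single node to $v(e)$ once for every port $e$. Define $Y\colon\ell^2(V)\to\ell^2(\mathcal Q\times[N])$ by
\[
Yf(q,h)=\frac1{\sqrt{b(q)}}\sum_{e\text{ of type }q}f(v(e),\sigma_e(h)).
\]
The map $Y$ respects the splitting into functions that are constant in the $[N]$-coordinate and functions that sum to zero in it. Let $Y_0$ be its restriction to the latter.

\begin{lemma}\label{lem:host}
For large $N$, the $\sigma_e$ can be chosen so that $\|Y_0\|\le\sqrt2$ and the incidence graph has girth greater than $g=\lfloor\sqrt{\log N}\rfloor$.
\end{lemma}

\begin{proof}
First choose the $\sigma_e$ independently and uniformly. View $YY^*$ as a $\mathcal Q\times\mathcal Q$ block matrix. Its diagonal blocks are identities, since a vertex has at most one port of each type. Its $(q,q')$ block is $(b(q)b(q'))^{-1/2}$ times a sum of at most $b(q)$ independent uniform permutation matrices, one for each vertex with ports of both types. By Theorem~\ref{thm:BC}, with high probability $\|Y_0\|^2\le1+2|\mathcal Q|/\sqrt{b_{\min}}\le1.2$.

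There are $N^{o(1)}$ connected graphs with at most $2g$ edges equipped with a map to the base multigraph. One with $i$ vertices and $j$ edges has at most $N^i(N-2g)^{-j}\le2N^{i-j}$ copies in the lift, in expectation. So with high probability there are at most $\sqrt N$ \emph{short} cycles, of length at most $g$, and they are pairwise vertex-disjoint.

We remove them by switchings, a standard device (compare \cite{Pa}). Pick an edge $e_i$ on each short cycle. Greedily pick an edge $e_i'$ above the same base edge, at distance greater than $g$ from all short cycles and from the other $e_j'$. This is possible because only $N^{1/2+o(1)}$ edges are excluded. Exchange the block endpoints of $e_i$ and $e_i'$. The result is again a lift. Different switchings affect disjoint $2\times2$ submatrices of $Y$, so $Y$ changes in norm by at most $2/\sqrt{b_{\min}}\le0.2$. Thus $\|Y_0\|\le\sqrt2$.

The new edges form a matching, and each has an endpoint on some $e_i'$. A short cycle in the new graph must use a new edge. Follow it through this edge into an endpoint of $e_i'$, and then along old edges until the next new edge begins. By the choice of $e_i'$, this happens at the other endpoint of $e_i'$. Then $e_i'$ lay on a short cycle of the old graph, a contradiction.
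\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Take the blocks of Lemma~\ref{lem:host}. Each is identified with $\Pi$, and each port of each vertex of $V$ belongs to exactly one block. Match the ports of each block $h$ by an independent copy $\pi_h$ of $\pi$. Let $G$ be the resulting graph on $V$, where a vertex has the color of the root of its type.

\emph{Local structure.} A cycle in $G$ gives a closed non-backtracking walk of twice its length in the incidence graph. So $G$ has girth greater than $2r+1$ when $N$ is large. We claim that for $k\le r$, the depth-$k$ forward branch of each port in $G$ is the one recorded in its type. Let $e$ be matched to a port $e'$ of the vertex $y$. By \eqref{eq:system}, the recorded forward branch of $e$ agrees to depth $r$ with the recorded backward branch of $e'$. The type of $y$ is a ball of $\cT$. So this backward branch, truncated at depth $k$, consists of the color of $y$ and the recorded depth-$(k-1)$ forward branches of the other ports of $y$. The claim follows by induction on $k$. Thus every vertex has the $r$-ball recorded in its type, and (a) holds.

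\emph{Spectrum.} Put $u_h=\pm\vartheta_0\pi_h$. Then $\sum_h\varphi(u_h)=\Phi_G(\pm\vartheta_0)$, and by \eqref{eq:mean},
\[
\bar\Phi=\sum_h\varphi(\EE u_h)=Y^*\big(\varphi(\pm\widehat K)\otimes1\big)Y .
\]
On functions that sum to zero in the $[N]$-coordinate, $\bar\Phi\le\frac12\|Y_0\|^2\le1$. On functions constant in that coordinate, $\bar\Phi$ acts as $\widehat\Psi^\pm$ on functions of the vertex type, and as $0$ on their complement. So by \eqref{eq:base}, $\bar\Phi\le1+CJ^{-1/2}+R$, where $R$ is $\widehat R^\pm$ acting on functions of the vertex type. The entries of $R$ are $O(1/N)$. By Proposition~\ref{prop:rewire}, for large $N$ some outcome satisfies
\[
\Phi_G(\pm\vartheta_0)\le1+CJ^{-1/2}+R
\]
for all signs under consideration.

By Lemma~\ref{lem:normal}(ii), corresponding entries of $1-\Phi(\pm\vartheta_0)$ and $\hat\gamma(\widetilde W\mp A_c)\hat\gamma$ differ by at most $C/J$ in $\cT$. These entries are determined by colored $1$-balls, so the same is true in $G$. Hence $\hat\gamma(\widetilde W\mp A_c)\hat\gamma+CJ^{-1/2}+R\ge0$ on $G$. Since $\hat\gamma\ge1/C$, we get
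\[
\ind\big(L_G^\pm+\eps/2+CJ^{-1/2}\big)\le m_\pm .
\]
The constant does not depend on $J$, so taking $J$ large proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphing}]
Record the degree in the coloring, and take $c=1$ and $W=z\deg$ with $z=\rho(\cT)$. Then $m_+\le1$ and $m_-=0$. For the graph $G$ of Theorem~\ref{thm:core}, the Markov operator has at most one eigenvalue above $z+\eps$ and none below $-z-\eps$. So $\rho(G)\le z+\eps$. Let $r\to\infty$ and $\eps\to0$. For the second statement take $z=\lambda(\cT)$ and use only $m_+\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:graphing} to $\cB$, and use Lemma~\ref{lem:lower} and Theorem~\ref{thm:JT}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:process}]
Let $\cT$ be the graphing of the random coloring with additional iid labels, and put $\rho_d=2\sqrt{d-1}/d$. Averaging over the sphere of radius $k$ is given by $p_k(\cM)$ for a polynomial $p_k$. So a centered block factor has $\Cov(f_u,f_v)=\langle p_k(\cM)f,f\rangle$. We use two standard facts about these spherical polynomials; see \cite{BSV}. First, the maximum of $|p_k|$ on $[-\rho_d,\rho_d]$ is $p_k(\rho_d)$, which is the coefficient in \eqref{eq:BSV}. Second, $t^j=\sum_kw_{jk}p_k(t)$, where $w_{jk}\ge0$ is the probability that the random walk is at distance $k$ after $j$ steps.

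Suppose that the coloring is modelled on graphs with $\rho(G_n)\to\rho_d$. By convergence of moments, the spectral measure of each centered block factor of the coloring is supported in $[-\rho_d,\rho_d]$. This gives \eqref{eq:BSV}.

Conversely, assume \eqref{eq:BSV}, and let $f$ be a centered block factor of the colors and labels, of radius $R$. At distances greater than $2R$, its covariances equal those of its conditional expectation given the colors. So $|\langle p_k(\cM)f,f\rangle|\le C_fp_k(\rho_d)$ for all $k$, and hence $|\langle\cM^jf,f\rangle|\le C_f\rho_d^{\,j}$ for all $j$. Such $f$ are dense among mean zero functions, so $\rho(\cT)\le\rho_d$. Now apply Theorem~\ref{thm:graphing} and the Alon--Boppana bound.
\end{proof}

\section{Beyond trees}\label{sec:beyond}

\subsection{Treeable graphings are limits of expanders}

Write $\Delta_H$ for the Laplacian of a graph or graphing $H$, and $\cE_H(f)=\langle\Delta_Hf,f\rangle$. We use Marrakchi's theorem \cite[Theorem A]{Ma}: if a countable group acts on a probability space $(X,\mu)$ preserving the measure and strongly ergodically, then there are a set $Y$ of positive measure, a finite set $S$ of group elements and $\kappa>0$ such that $\|f\one_Y\|\le\kappa\sum_{g\in S}\|gf-f\|$ whenever $\int_Yf=0$. Recall that spectral gap implies strong ergodicity, and that strong ergodicity depends only on the orbits.

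\begin{proof}[Proof of Theorem~\ref{thm:treeable}]
Let $\cT$ be an acyclic Borel graph with the same components as $\cG$. Let $\cT_k$ consist of its edges whose ends are at $\cG$-distance at most $k$. Each $\cT_k$ is an acyclic graphing of bounded degree, and so is a finite union of Borel matchings. The corresponding involutions generate a strongly ergodic action. By Marrakchi's theorem there are $Y$, $k$ and $\delta>0$ with
\begin{equation}\label{eq:localgap}
\ind(\Delta_{\cT_k}-\delta\one_Y)\le1 .
\end{equation}

Next we find a local certificate that controls $f$ outside $Y$. Since $\cG$ has a spectral gap, $\Delta_\cG+\one_Y\ge3\alpha$ for some $\alpha\in(0,1)$. The function $\psi=(\Delta_\cG+\one_Y-2\alpha)^{-1}1$ is positive, by a Neumann series with nonnegative terms. It satisfies $\sum_{y\sim x}\psi(y)/\psi(x)\le\deg x+\one_Y(x)-2\alpha$. Round each ratio $\psi(y)/\psi(x)$ up to a multiple $w(x,y)$ of $\alpha/D$. Then $w$ takes finitely many values, $w(x,y)w(y,x)\ge1$, and
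\begin{equation}\label{eq:cert}
\deg x-\sum_{y\sim x}w(x,y)\ge\alpha-\one_Y(x).
\end{equation}
In any finite graph $G$ with positive weights such that $w(x,y)w(y,x)\ge1$, we have $2f(x)f(y)\le w(x,y)f(x)^2+w(y,x)f(y)^2$. Hence
\begin{equation}\label{eq:hardy}
\cE_G(f)\ge\sum_x\Big(\deg x-\sum_{y\sim x}w(x,y)\Big)f(x)^2 .
\end{equation}

For $n\ge k$, let $\cG_n$ consist of the edges of $\cG$ whose ends are at $\cT_n$-distance at most $n$. These graphs increase to $\cG$. Choose a coloring that is injective on $\cT_n$-balls of radius $2n$ and records $Y$, $\cT_k$, $\cG_n$ and $w$. Apply Theorem~\ref{thm:core} to $\cT_n$, with $L^+=\Delta_{\cT_k}-\delta\one_Y$, $r=3n^2$ and $\eps=1/n$. From the colors of the resulting finite graph we read off a set $Y_n$, a graph $H_n$ corresponding to $\cT_k$, and a graph $G_n$ corresponding to $\cG_n$, with weights $w$. By (a), these converge jointly to $(Y,\cT_k,\cG,w)$. By (b), there is a hyperplane of functions $f$ on which
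\begin{equation}\label{eq:hyperplane}
\delta\|f\one_{Y_n}\|^2\le\cE_{H_n}(f)+\|f\|^2/n .
\end{equation}

The set $Z_n$ of vertices of $G_n$ violating \eqref{eq:cert} has density $o(1)$. So does the set of edges of $H_n$ whose ends are at $G_n$-distance more than $k$. Add these edges to $G_n$, together with a matching of $Z_n\setminus Y_n$ into $Y_n$. The new graphs $G_n'$ have bounded degree and still converge to $\cG$. With constants independent of $n$, we have $\cE_{H_n}\le C\cE_{G_n'}$. By \eqref{eq:hardy} and the added matching,
\[
\alpha\|f\|^2\le\cE_{G_n}(f)+\|f\one_{Y_n}\|^2+C\|f\one_{Z_n}\|^2\le C\big(\cE_{G_n'}(f)+\|f\one_{Y_n}\|^2\big).
\]
Together with \eqref{eq:hyperplane}, this gives $\|f\|^2\le C\cE_{G_n'}(f)$ on a hyperplane, for large $n$. So $(G_n')$ is an expander sequence.

The second assertion follows from the first, Lemma~\ref{lem:lower} and Theorem~\ref{thm:JT}.
\end{proof}

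\subsection{A quasi-tree with no optimal approximation}

The obstruction is the classical one: the unilateral shift is an isometry that is not onto, and this cannot happen in finite dimension. The point is to express it through a single operator with nonnegative coefficients.

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Fix $\tau=10^{-3}$.

\emph{Two Markov operators.} Let $\Omega=\{\pm1\}^{\{0,1,\dots\}}$ carry the uniform product measure, with orthonormal basis $\chi_S(\omega)=\prod_{i\in S}\omega_i$. Define
\[
A\chi_S=\tau^{|S|}\chi_{S+1},\qquad B\chi_S=\one_{\{0\notin S\}}(-1)^{|S|}\chi_{S-1}.
\]
Both are measure preserving Markov operators. The first shifts and adds noise. The second shifts the other way, negates, and inserts a fresh bit. We have $(BA+\tau)A\chi_S=\tau^{|S|}((-\tau)^{|S|}+\tau)\chi_{S+1}$, so $(BA+\tau)A$ has norm at most $2\tau^3$ on mean zero functions. The function $\xi=\chi_{\{0\}}$ satisfies $(BA+\tau)\xi=0$ and $A^*\xi=0$.

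\emph{The action.} Let $\Omega'$ be a non-atomic standard probability space, and let $E$ denote conditional expectation onto $\Omega$. There is an automorphism $T$ of $\Omega\times\Omega'$ whose Koopman operator satisfies $ETE=AE$. To see this, multiply the coupling that defines $A$ by $[0,1]$, and identify the product with $\Omega\times\Omega'$ over each of its two projections to $\Omega$. Realize $\Omega'$ as a Bernoulli shift of the free group of rank $m$, and let $O$ be the average of its generators. Then $\|O-E\|\le2/\sqrt m$. So $OTO$ is an average of $m^2$ automorphisms and is within $4/\sqrt m$ of $AE$. Do the same for $B$.

Let $F$ be free on $2m^2$ generators, acting through these automorphisms. Take the product with the Bernoulli shift of $F$, which makes the action free. This adds a multiple of the regular representation, where an average of $m^2$ generators has norm at most $2/m$. Let $\mathsf A,\mathsf B\in\RR[F]$ be the averages of the two families of generators. For large $m$, their Koopman operators are within $\tau^3$ of $AE$ and $BE$. Let $\mathsf U$ be the average of all generators and their inverses, and put
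\[
\mathsf C=\frac{(\mathsf B\mathsf A+\tau)\mathsf A}{1+\tau},\qquad\nu=(1-\tau^6)\,\mathsf C^*\mathsf C+\tau^6\,\mathsf U .
\]
On mean zero functions $\|\mathsf C\|\le6\tau^3$, so $\rho(\cG)\le37\tau^6$. Color the space by $\xi$, and note that $\|(\mathsf B\mathsf A+\tau)\xi\|\le2\tau^3$ and $\|\mathsf A^*\xi\|\le\tau^3$.

\emph{Finite models.} Suppose that $G_n\to\cG$ and $\rho(G_n)\le100\tau^6$ for all $n$. We derive a contradiction, which proves the theorem on passing to subsequences. Call a vertex \emph{good} if its labelled $6$-ball is that of the Cayley graph. All but a proportion $o(1)$ of the vertices are good. The edges labelled by generators with both ends good define partial permutations. These give contractions $A_n$, $B_n$, $C_n$ with nonnegative entries, corresponding to $\mathsf A$, $\mathsf B$, $\mathsf C$. Let $M_n$ be the Markov operator of $G_n$. For $f$ supported on good vertices,
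\begin{equation}\label{eq:mix}
\langle M_nf,f\rangle\le100\tau^6\|f\|^2+(1+o(1))\frac{(\sum_xf(x))^2}{|V(G_n)|}.
\end{equation}

Let $f$ be a unit vector with zero sum. Write $f=f_1+f_2$, where $f_1$ is its restriction to the vertices within distance $6$ of a vertex that is not good. The matrix $(1-\tau^6)C_n^*C_n$ is supported on good vertices and is entrywise at most $M_n$. The support of $f_1$ has density $o(1)$. So \eqref{eq:mix}, applied to $|f_1|$ restricted to good vertices, gives $\|C_nf_1\|^2\le200\tau^6+o(1)$. Near the support of $f_2$ the formula for $\nu$ holds exactly, and $\sum f_2=-\sum f_1=o(|V(G_n)|^{1/2})$. So \eqref{eq:mix} gives $\|C_nf_2\|^2\le202\tau^6+o(1)$. Hence $\|C_nf\|\le31\tau^3$ for large $n$.

The operators $A_n$, $B_n$ and their adjoints fix the constant unit vector up to $o(1)$. Let $A'$, $B'$ be their compressions to zero-sum vectors, and let $\xi'$ be the centered and normalized coloring. For large $n$, the last estimate and local convergence give
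\[
\|(B'A'+\tau)A'\|\le32\tau^3,\qquad\|(B'A'+\tau)\xi'\|\le3\tau^3,\qquad\|A'^*\xi'\|\le2\tau^3 .
\]
Let $\mathcal W$ be the span of the left singular vectors of $A'$ with singular value at least $\tau/2$. Each $w\in\mathcal W$ equals $A'v$ for some $v$ with $\|v\|\le2\|w\|/\tau$. So $\|(B'A'+\tau)w\|\le64\tau^2\|w\|$. The projection of $\xi'$ onto $\mathcal W$ has norm at most $4\tau^2$. Thus $\xi'\notin\mathcal W$, and every $y=w+t\xi'$ has $\|w\|,|t|\le2\|y\|$. Consequently
\[
\|A'y\|\ge\|B'A'y\|\ge(\tau-128\tau^2-6\tau^3)\|y\|\ge\tfrac\tau2\|y\|\qquad(y\in\mathcal W+\RR\xi').
\]
So $A'$ has at least $\dim\mathcal W+1$ singular values of size at least $\tau/2$. This contradicts the definition of $\mathcal W$.
\end{proof}

\section{Further directions}

Our graphs meet the optimal bound only up to $o(1)$. Interlacing families \cite{MSS} might remove this error, at least for the second largest eigenvalue.

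\begin{question}
Can every coloring satisfying \eqref{eq:BSV} be modelled on graphs with $\lambda(G_n)\le2\sqrt{d-1}/d$?
\end{question}

The construction of Section~\ref{sec:trees} controls the extreme eigenvalues, but it need not preserve gaps inside the spectrum. Theorem~\ref{thm:counter} rules out strong convergence in general, but does not decide what happens for the simple random walk alone.

\begin{question}
Is every unimodular random tree of bounded degree the local limit of graphs whose spectra converge in the Hausdorff distance to the spectrum of its Bernoulli graphing?
\end{question}

Finally, the example in Theorem~\ref{thm:counter} relies on a carefully chosen action, which suggests looking at Bernoulli shifts.

\begin{question}
Is every Cayley graph of an infinite finitely generated treeable group a local limit of almost Ramanujan graphs?
\end{question}

\end{document}
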